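\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.08in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathsf T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Supp}{\operatorname{Supp}}
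\newcommand{\NS}{\operatorname{NS}}
\newcommand{\GV}{\mathrm{GV}}

\title[Hyperelliptic Jacobians in positive characteristic]{Theta singularities and hyperelliptic Jacobians in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $(A,[\Theta])$ be a principally polarized abelian variety over an algebraically closed field of characteristic $p>0$, with $p=2$ allowed, and assume that $A$ contains no supersingular abelian surface. We prove that if the singular locus of $\Theta$ has codimension three in $A$, then $(A,[\Theta])$ is a hyperelliptic Jacobian. Over the complex numbers this is a recent theorem of Huang--Jiang and Meng--Popa. Their proofs use Hodge theory and Chen's work on GV surfaces. We replace the first by a generic vanishing theorem on absolute integral closures, and the second by a direct construction of the curve. As a corollary, the base scheme of a separable polarization on such an abelian variety is generically reduced along its components of codimension two.
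\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

The theta divisor of a hyperelliptic Jacobian of dimension $g\geq3$ has a singular locus of dimension $g-3$, in every characteristic. Over $\mathbf C$, this is the largest dimension possible for an irreducible theta divisor, by Ein--Lazarsfeld \cite{EL97}. Beauville conjectured that it occurs only for hyperelliptic Jacobians, see \cite{Debarre06}, and he proved this for $g\leq5$ using Prym varieties \cite{Beauville77}. The conjecture over $\mathbf C$ has now been proved by Huang--Jiang \cite{HJ26} and, independently, by Meng--Popa \cite{MP26}. By spreading out, their theorem also holds when $p$ exceeds an unspecified bound depending on $g$. Our main result applies to every $p$ and every $g$, under the following hypothesis on the abelian variety:
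\begin{equation}\tag{$*$}\label{star}
 A\text{ contains no supersingular abelian surface.}
\end{equation}
This holds, for example, if $A$ is simple, or if $A$ has $p$-rank at least $\dim A-1$. In particular it holds for all ordinary abelian varieties.

\begin{theorem}\label{thm:main}
Let $(A,[\Theta])$ be a principally polarized abelian variety over $k$ satisfying \eqref{star}. If
\[
 \codim_A\Sing(\Theta)=3,
\]
then $(A,[\Theta])$ is the principally polarized Jacobian of a smooth hyperelliptic curve.
\end{theorem}

We have not been able to remove \eqref{star}, and we know no counterexample without it. The hypothesis enters only through the theorem of Pink--Roessler on subvarieties stable under multiplication by an integer (Theorem~\ref{thm:PR}).

Over $\mathbf C$, Debarre \cite{Debarre06} related Beauville's conjecture to base loci of polarizations. His construction gives the following counterpart of \cite[Theorem~1.2]{HJ26}.

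\begin{theorem}\label{thm:base}
Let $A$ be an abelian variety over $k$ satisfying \eqref{star}, and let $L$ be an ample line bundle with $p\nmid\chi(L)$. Then $\operatorname{Bs}|L|$ is generically reduced along each of its irreducible components of codimension two.
\end{theorem}

The assumption on $\chi(L)$ cannot be dropped; see Example~\ref{ex:base}.

The proofs in \cite{HJ26,MP26} have three steps. A vanishing theorem for higher multiplier ideals \cite{SY26}, or for Hodge ideals, produces an ideal $J$ cosupported in $\Sing(\Theta)$ such that $J(2\Theta)$ satisfies $\mathrm{IT}_0$. This is shown to force $J(\Theta)$ to be a $\GV$ sheaf. Finally, Chen's results \cite{Chen26} identify the abelian variety. The first step depends on Hodge theory, and both Kodaira vanishing and generic vanishing can fail in characteristic $p$. Our main cohomological result reaches the $\GV$ property without passing through $\mathrm{IT}_0$.

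\begin{theorem}\label{thm:gv}
Let $(A,[\Theta])$ be an indecomposable principally polarized abelian variety of dimension $g\geq4$ satisfying \eqref{star}, with $\Theta$ symmetric of class $\theta$. Let $Z$ be an irreducible component of $\Sing(\Theta)$ of codimension three in $A$, with its reduced structure. Then $Z$ is normal and Cohen--Macaulay, $I_Z(\Theta)$ is a $\GV$ sheaf, and
\[
 Z=-Z,\qquad [Z]=\theta^3/6 .
\]
\end{theorem}

Generic vanishing up to Frobenius was developed by Hacon--Patakfalvi \cite{HP16,HP20} and Baudin \cite{Baudin25}, who also use the theorem of Pink--Roessler. Combining their methods with Bhatt's vanishing theorems \cite{Bhatt12}, we obtain a vanishing theorem on absolute integral closures at every point of the dual abelian variety (Theorem~\ref{thm:vanishing}).

Here is the idea of the proof of Theorem~\ref{thm:gv}. The equation of $\Theta$ gives a distinguished section $1$ of a twist of the Fourier--Mukai transform of $\OO_Z(\Theta)$. The $\GV$ property follows once the morphism $f\mapsto f\otimes1-1\otimes f$ is known to vanish; this is a variant of the symmetry argument of \cite{HJ26,MP26}. We regard this morphism as a cohomology class on $A^3$. Finite covers in one variable, together with the Gauss map, kill the class after its coefficients are enlarged. Finite covers in a second variable show that enlarging the coefficients loses no information. We take no cover in the third variable, and so obtain a conclusion about $Z$ itself.

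To deduce Theorem~\ref{thm:main}, we use the Hessian of $\Theta$ along $Z$ to show that $2K_Z\sim3\Theta|_Z$. It follows that the theta-dual surface $S$ of $Z$ meets $b-S$, for suitable $b\in S$, in a singular curve of twice the minimal class. This curve has a component of minimal class.

Section~\ref{sec:prelim} collects the results that we quote, and Section~\ref{sec:vanishing} contains the vanishing theorem. Theorem~\ref{thm:gv} is proved in Sections~\ref{sec:criterion} and~\ref{sec:singular}, Theorem~\ref{thm:main} in Section~\ref{sec:jacobian}, and Theorem~\ref{thm:base} in Section~\ref{sec:base}.

\section{Preliminaries}\label{sec:prelim}

Varieties are integral. Complexes are bounded and have quasi-coherent cohomology, their tensor products are derived, and $E^\vee=\RR\mathcal Hom(E,\OO_A)$. Sheaves on subschemes of $A$ are regarded as sheaves on $A$.

\subsection{Notation and the Fourier--Mukai transform}
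Let $(A,[\Theta])$ be principally polarized of dimension $g$. We take $\Theta$ symmetric, with equation $\vartheta$ and class $\theta$. Let $\Theta_b$ be the divisor of $\vartheta_b=\vartheta(\,\cdot+b)$. We identify $A$ with its dual by $b\mapsto P_b=\OO_A(\Theta_b-\Theta)$. The Poincar\'e bundle is $\mathcal P=\OO(m^*\Theta-p_1^*\Theta-p_2^*\Theta)$, where $m$ is the addition map, and $\Phi$ is the associated Fourier--Mukai equivalence \cite{Mukai81}. A coherent sheaf $E$ is $\GV$ if $\{b:H^i(E\otimes P_b)\neq0\}$ has codimension at least $i$ for all $i$.

For an abelian subvariety $B\subseteq A$, let $f_B:A\to\widehat B$ be dual to the inclusion. The restriction of $f_B$ to $B$ is an isogeny, and $P_b$ is a pullback under $f_B$ when $b\in B$.

Cycle classes and Chern characters are taken in $H^*(A,\mathbf Q_\ell)$, with $\ell\neq p$. On even cohomology, $\Phi$ is self-adjoint, maps $H^{2i}$ isomorphically to $H^{2g-2i}$, turns the Pontryagin product $*$ into the cup product, and satisfies
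\begin{equation}\label{eq:fourier}
 \Phi\bigl(\theta^i/i!\bigr)=(-\theta)^{g-i}/(g-i)! .
\end{equation}
Let $V$ be a subvariety of dimension $s<g$. Then $\theta\cdot\Phi(\theta^{s+1}*[V])$ is a nonzero multiple of $\theta^s\cdot[V]$, so
\begin{equation}\label{eq:pontryagin}
 \theta^{s+1}*[V]\neq0 .
\end{equation}

The \emph{eigenvalues} of $D\in\NS(A)$ are the $g$ roots of the monic integral polynomial $(t\theta-D)^g/g!$. They are the eigenvalues of the Rosati-symmetric endomorphism $\phi_\theta^{-1}\phi_D$. They are real, and they are nonnegative if $D$ is nef; see \cite[\S\S16, 21]{Mumford70}.

\begin{lemma}\label{lem:nef}
If $(A,[\Theta])$ is indecomposable, then $\theta$ is not a sum of two nonzero nef classes in $\NS(A)$. In particular $\Theta$ is integral.
\end{lemma}

\begin{proof}
If $D$ and $\theta-D$ are nef, the eigenvalues of $D$ lie in $[0,1]$. The product of the nonzero ones is an integer, so they all equal $1$. Thus $\phi_\theta^{-1}\phi_D$ is a symmetric idempotent. It splits $(A,[\Theta])$ unless $D=0$ or $D=\theta$.
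\end{proof}

\subsection{Depth}
Let $y$ be a point of a variety, not necessarily closed, with closure $\bar y$. For a complex $E$, let $\depth_yE$ be the least $i$ with $H^i_{\mm_y}(E_y)\neq0$. By the coniveau spectral sequence, if $\depth_yE\geq n$ at all points of a closed subset $T$, then $\RR\underline\Gamma_TE\in D^{\geq n}$. If moreover the inequality is strict at all points of a closed subset $T'\subseteq T$, then $\mathcal H^n_T(E)$ has no nonzero local section supported on $T'$.

\begin{lemma}\label{lem:depth}
Let $E$ and $Q$ be complexes on a smooth variety $Y$. If $Q\otimes k(y)\in D^{\geq j}$, then $\depth_y(E\otimes Q)\geq\depth_yE+j$. If $\depth_y(E\otimes Q)\geq n$ for all $y$, then $H^i(Y,E\otimes Q)=0$ for $i<n$.
\end{lemma}

\begin{proof}
We have $\RR\Gamma_{\mm_y}(E_y\otimes Q_y)=\RR\Gamma_{\mm_y}(E_y)\otimes Q_y$, and each $H^i_{\mm_y}(E_y)$ is a filtered union of modules of finite length. This gives the first assertion. The second follows from the coniveau spectral sequence.
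\end{proof}

\subsection{Absolute integral closures}
For a variety $X$ over $k$, let $\OO_X^+$ be the integral closure of $\OO_X$ in an algebraic closure of $k(X)$. Its cohomology is the colimit of the cohomology of the finite covers of $X$. For reduced $X$ we take the product over the irreducible components. On a base change $X_K$, the symbol $\OO_X^+$ always means the \emph{pullback} of this sheaf, so that only covers defined over $k$ occur. Recall that line bundles, their sections, and effective Cartier divisors acquire roots of any given order on a finite cover.

\begin{theorem}\label{thm:plus}
Let $h:X\to Y$ be a projective surjective morphism of varieties over $k$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item One has $\RR h_*\OO_X^+\simeq\OO_Y^+$.
\item If a line bundle $L$ is $h$-semiample and $h$-big, then for all $y\in Y$,
\[
 \depth_y\RR h_*(\OO_X^+\otimes L^{-1})\geq\dim X-\dim\bar y .
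\]
\end{enumerate}
In particular, $\depth_x\OO_X^+\geq\dim X-\dim\bar x$. If $X$ is projective and $L$ is ample, then $H^i(X,\OO_X^+\otimes L^{-1})=0$ for $i<\dim X$.
\end{theorem}

\begin{proof}
Part~(i) follows from \cite[Theorem~1.5]{Bhatt12} by passing to the colimit. Part~(ii) goes back to Hochster--Huneke \cite{HH92} and Bhatt \cite{Bhatt12}. In this form it is \cite[Theorem~C]{BMP23}, applied over $\OO_{Y,y}$.
\end{proof}

\subsection{Invariant subvarieties}
Condition \eqref{star} passes to quotients and to isogenous abelian varieties. It is also preserved by extensions of algebraically closed fields, which create no new abelian subvarieties or torsion points.

\begin{theorem}\label{thm:PR}
Let $A$ satisfy \eqref{star}, and let $V\subseteq A$ be a subvariety with $nV=V$ for some integer $n\geq2$. Then $V$ is a translate of an abelian subvariety by a torsion point.
\end{theorem}

\begin{proof}
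Let $\overline V$ be the image of $V$ in $A/\operatorname{Stab}(V)$. By Pink--Roessler \cite[Theorem~3.1]{PR04}, a translate of $\overline V$ lies in a sum of images of abelian varieties on each of which some power of $[n]$ is either the identity or the Frobenius endomorphism of a model over a finite field. Such abelian varieties are zero or supersingular. By \eqref{star} the sum has dimension at most one. Since $\overline V$ has trivial stabilizer, it is a point. Hence $V=a+B$ for an abelian subvariety $B$, and $(n-1)a\in B$.
\end{proof}

\subsection{Jacobian criteria}

\begin{theorem}\label{thm:criteria}
Let $(A,[\Theta])$ be an indecomposable principally polarized abelian variety of dimension $g\geq3$ over $k$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $g=3$, or if $A$ contains an integral curve of class $\theta^{g-1}/(g-1)!$, then $(A,[\Theta])$ is the Jacobian of a smooth curve.
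\item If it is a Jacobian and $\dim\Sing(\Theta)=g-3$, then the curve is hyperelliptic.
\end{enumerate}
\end{theorem}

\begin{proof}
Part~(i) is due to Oort--Ueno \cite{OU73} and Matsusaka \cite{Matsusaka59}; see also \cite{Collino84}. For~(ii), one has $\Sing(\Theta)=W^1_{g-1}$ by \cite{Kempf73}, and Martens' theorem \cite{Martens67} applies. Its proof in \cite[Chapter~IV, \S5]{ACGH85}, by the base-point-free pencil trick and Clifford's theorem, is valid in every characteristic.
\end{proof}

\section{Generic vanishing on absolute integral closures}\label{sec:vanishing}

In Sections~\ref{sec:vanishing}--\ref{sec:jacobian}, we assume that $(A,[\Theta])$ satisfies \eqref{star} and that $g\geq2$.

\begin{theorem}\label{thm:vanishing}
Let $K\supseteq k$ be algebraically closed and let $b\in A(K)$. There are an abelian subvariety $B\subseteq A$ and a torsion point $t$, with $b\in t+B(K)$, that have the following property. Let $X$ be a projective variety over $k$ with morphisms $a:X\to A$ and $\gamma:X\to\PP^N$, where $N\geq0$. Let $H$ be a line bundle with a positive power isomorphic to $\gamma^*\OO(1)$. Then
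\[
 H^i\bigl(X_K,\OO_X^+\otimes H^{-1}\otimes a^*P_b\bigr)=0
 \qquad\text{for }i<\dim\,(\gamma,f_Ba)(X).
\]
\end{theorem}

\begin{proof}
As $e$ grows, the Zariski closures of the sets $\{p^jb:j\geq e\}$ stabilize to a closed set whose components are permuted by $[p]$. By Theorem~\ref{thm:PR}, any one of these components is a torsion translate of an abelian subvariety $B$. Hence $b=t+b_0$ with $t$ torsion and $b_0\in B(K)$. Since $p^jt$ takes finitely many values, the points $p^jb_0$ are dense in $B_K$.

We may replace $X$ by a finite cover. We can thus trivialize $a^*P_t$ and, after extracting roots of the coordinates, assume that $H=\gamma^*\OO(1)$. By Theorem~\ref{thm:plus}(i) we may then assume that $b=b_0$ and $X\subseteq\PP^N\times\widehat B$. Fix $i<\dim X$ and a finite cover $Y\to X$. We have to kill $H^i(Y_K,H^{-1}\otimes P_b)$ by a further finite cover defined over $k$. For a finite cover $Y'\to Y$, an integer $n\geq1$ and a geometric point $u$ of $B$, consider the pullback
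\begin{equation}\label{eq:pullback}
 H^i(Y,H^{-n}\otimes P_u)\longrightarrow H^i(Y',H^{-n}\otimes P_u),
\end{equation}
where we omit the field extension from the notation.

\emph{Step 1. For fixed $n$ and generic $u$, some $Y'$ makes \eqref{eq:pullback} zero.}
We follow Hacon \cite{Hacon04}. Let $Q_Y=\RR p_{2*}(H^{-n}\otimes\mathcal P_B)$, a complex on $B$, where $\mathcal P_B$ is the pullback to $Y\times B$ of the Poincar\'e bundle of $\widehat B\times B$. Choose an ample $L$ on $B$ such that all $\mathcal H^j(Q_Y)\otimes L$ are globally generated and have no higher cohomology. Then
\[
 H^0\bigl(B,\mathcal H^i(Q_Y)\otimes L\bigr)=H^i(B,Q_Y\otimes L)=H^i(Y,H^{-n}\otimes\widehat L),
\]
where $\widehat L$ is the Fourier--Mukai transform of $L$. The pullback of $\widehat L$ under $\phi_L:B\to\widehat B$ is a direct sum of copies of $L^{-1}$ \cite{Mukai81}. So $H^{-n}\otimes\widehat L$ becomes a sum of anti-ample line bundles on a finite cover of $Y$. By Theorem~\ref{thm:plus}, the last group dies on some $Y'$. Then $\mathcal H^i(Q_Y)\to\mathcal H^i(Q_{Y'})$ is zero.

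\emph{Step 2. For generic $u$, a single $Y'$ works for all $n\geq1$.}
Choose $Y''$ that works for $1\leq n\leq N+1$. Let $T_0,\dots,T_N$ be the coordinates on $\PP^N$. By duality,
\[
 \bigoplus_{n\geq1}H^i(Y'',H^{-n}\otimes P_u)^*
\]
is a finitely generated graded module over the polynomial ring in the $T_j$. Choose a power $q$ of $p$ such that it is generated in degrees at most $q$. The same bound holds for $qu$, which is also generic. Let $Y'\to Y''$ be the cover $(Y'')^{1/q}$. Then \eqref{eq:pullback} is identified with the map
\[
 \rho:H^i(Y,H^{-n}\otimes P_u)\longrightarrow H^i(Y'',H^{-nq}\otimes P_{qu})
\]
given by pullback and $q$-th power. It satisfies $\rho(T_j\alpha)=T_j^q\rho(\alpha)$.

Let $\alpha$ be a class with $n\geq N+2$. By induction on $n$, we have $T_j^q\rho(\alpha)=0$ for all $j$. Every monomial of degree $(n-1)q$ is divisible by some $T_j^q$, and so kills $\rho(\alpha)$. By the choice of $q$, this forces $\rho(\alpha)=0$.

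\emph{Step 3. Conclusion.}
The modules $\bigoplus_{n\geq1}R^jp_{2*}(\omega_Y^\bullet\otimes H^n\otimes\mathcal P_B^{-1})$, and their analogues for $Y'$, are finitely generated over $\OO_B[T_0,\dots,T_N]$. By generic freeness they are all flat over a dense open set $U\subseteq B$, where their formation commutes with base change. By duality, \eqref{eq:pullback} is therefore zero for all $n\geq1$ and all geometric points $u$ of $U$. Now choose a power $r$ of $p$ with $rb\in U(K)$. The pullback of $H^i(Y,H^{-1}\otimes P_b)$ to $(Y')^{1/r}$ factors through \eqref{eq:pullback} with $(n,u)=(r,rb)$, and so is zero.
\end{proof}

The next proposition is essentially the $F$-regularity theorem of Hacon--Patakfalvi \cite{HP20}. We include a proof under our hypothesis.

\begin{proposition}\label{prop:splinter}
Suppose that $(A,[\Theta])$ is indecomposable, and let $b\in A(K)$ be a geometric generic point. Then the map
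\[
 H^{g-1}(\Theta_K,P_b)\longrightarrow H^{g-1}(\Theta_K,\OO_\Theta^+\otimes P_b)
\]
is injective, and its source is one-dimensional. For every finite cover $\pi:\Theta'\to\Theta$, the map $\OO_\Theta\to\pi_*\OO_{\Theta'}$ splits locally. In particular, $\Theta$ is normal.
\end{proposition}

\begin{proof}
Let $y\in A$, and let $B$ be attached to a geometric point over $y$ by Theorem~\ref{thm:vanishing}. Then $\dim B\geq\dim\bar y$, and $\dim f_B(\Theta)=\min\{\dim B,g-1\}$ because $\Theta$ is ample. By Lemma~\ref{lem:depth}, $\Phi(\OO_\Theta^+)$ has depth at least $g-1$ at the generic point and at least $g$ elsewhere. As it lies in $D^{\leq g-1}$, it is a torsion-free sheaf placed in degree $g-1$. The ideal sequence of $\Theta$ shows that $\Phi(\OO_\Theta)$ is a sheaf of rank one in the same degree. The map between them is nonzero, since $\Phi$ is an equivalence. It is therefore nonzero at the generic point, which is the first assertion.

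Dually, for general $a\in A$, the section $\vartheta_a|_\Theta$ of $\omega_\Theta\otimes P_a$ is the trace of a section of $\pi_*\omega_{\Theta'}\otimes P_a$. These sections have no common zero. So the trace $\pi_*\omega_{\Theta'}=\mathcal Hom(\pi_*\OO_{\Theta'},\omega_\Theta)\to\omega_\Theta$ is surjective. Since $\omega_\Theta$ is invertible, this gives the local splittings. Normality follows by taking $\pi$ to be the normalization.
\end{proof}

We deduce a case of Debarre's addition theorem \cite[Chapitre~VIII]{Debarre99}. For related results in positive characteristic, see Debarre--Moonen \cite{DM25}.

\begin{corollary}\label{cor:addition}
Suppose that $(A,[\Theta])$ is indecomposable. If $V$ and $W$ are subvarieties with $V+W=\Theta$, then $\dim V+\dim W=g-1$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:plus}(i), applied to $V\times W\to\Theta$, the nonzero map of Proposition~\ref{prop:splinter} factors through
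\[
 H^{g-1}\bigl((V\times W)_K,(\OO_V^+\otimes P_b)\boxtimes(\OO_W^+\otimes P_b)\bigr).
\]
For generic $b$ we have $B=A$ in Theorem~\ref{thm:vanishing}. By the K\"unneth formula, this sheaf has cohomology only in degree $\dim V+\dim W$.
\end{proof}

\section{A criterion for GV-subschemes}\label{sec:criterion}

Assume that $(A,[\Theta])$ is indecomposable. Let $X_0\subset\Theta$ be a subvariety of dimension $d$, with $1\leq d\leq g-2$, and put $c=g-d$. Let $X$ be either $X_0$ or the reduced scheme $X_0\cup(-X_0)$.

We first replace $\OO_X$ by a complex of maximal depth. Let $\nu:X^\nu\to X$ be the normalization, and put
\[
 \omega=\nu_*\omega_{X^\nu},\qquad F=\omega^\vee[c].
\]
Then $F\in D^{\geq0}$ and $\mathcal H^0(F)=\nu_*\OO_{X^\nu}$. By Serre duality, the twists of $F$ by line bundles have cohomology only in degrees $0,\dots,d$. By local duality, for every field extension $K$ of $k$,
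\begin{equation}\label{eq:depthF}
 \depth_xF_K\geq d-\dim\bar x\qquad(x\in X_K).
\end{equation}
Since $\omega$ satisfies $S_2$, the support of $\mathcal H^j(F)$ has codimension at least $j+2$ in $X$ for $j>0$. Theorem~\ref{thm:plus} then gives $\operatorname{Ext}^{j+1}(\mathcal H^j(F),\OO_X^+)=0$ for $j>0$. So the inclusion $\mathcal H^0(F)\subset\OO_X^+$ extends to $F$, and the natural map $\OO_A\to\OO_X^+$ factors as
\[
 \OO_A\xrightarrow{\ \varepsilon\ }F\xrightarrow{\ \varphi\ }\OO_X^+ .
\]

Define equivalences
\[
 \TT(E)=\RR p_{2*}\bigl(p_1^*E\otimes\OO(m^*\Theta)\bigr),\qquad
 \TT'(E)=\RR p_{2*}\bigl(p_1^*E\otimes\OO(-m^*\Theta)\bigr).
\]
Thus $\TT(E)=\Phi(E(\Theta))\otimes\OO_A(\Theta)$ has derived fiber $\RR\Gamma(A,E(\Theta_b))$ at $b$. We have $\TT(\OO_A)=\OO_A$, and $\TT(E)^\vee=\TT'(E^\vee)[g]$ for coherent $E$. For any complex $E$ put
\[
 \HH^i(E)=H^i\bigl(A,\TT'(E)\otimes\TT(F)\otimes\TT(\OO_X^+)\bigr).
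\]
For coherent $E$ we then have, functorially in $E$,
\begin{equation}\label{eq:hom}
 \Hom\bigl(\TT(E),\TT(F)\otimes\TT(\OO_X^+)\bigr)=\HH^g(E^\vee).
\end{equation}

We need a second description of $\HH^i$. Let $(w,x,y)$ be coordinates on $A^3$, and let $\mathcal L$ be the pullback of $\mathcal P^{-1}$ under $(x-w,y-w)$. By the theorem of the cube, on $A^3\times A$ with last coordinate $b$ we have
\[
 \OO\bigl((x+b)^*\Theta+(y+b)^*\Theta-(w+b)^*\Theta\bigr)
 \simeq\mathcal L\otimes\OO\bigl((x+y-w+b)^*\Theta\bigr).
\]
Pushing forward along $b$ gives
\begin{equation}\label{eq:triple}
 \HH^i(E)=H^i\bigl(A^3,(E\boxtimes F\boxtimes\OO_X^+)\otimes\mathcal L\bigr).
\end{equation}
For fixed $(w,x)$ the bundle $\mathcal L$ restricts to $P_{w-x}$. For fixed $(x,y)$ it restricts to $\OO_A(-2\Theta)\otimes P_{x+y}$.

\begin{lemma}\label{lem:left}
If $E\in D^{\geq0}$, then $\HH^i(E)=0$ for $i<d$.
\end{lemma}

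\begin{proof}
Apply Lemma~\ref{lem:depth} to \eqref{eq:triple} in the variable $w$. It suffices to show, for each geometric point $w\in A(K)$, that $(F\boxtimes\OO_X^+)\otimes\mathcal L$ has no cohomology on $\{w\}\times A_K^2$ in degrees less than $d$. Apply the lemma again, in the variable $x$. By \eqref{eq:depthF}, it suffices to show for each point $x\in X_K$ that $\OO_X^+\otimes P_{w-x}$ has no cohomology in degrees less than $\dim\bar x$.

Let $B$ and $t$ be attached to $w-x$ by Theorem~\ref{thm:vanishing}. Then $w-\bar x\subseteq t+B_K$, so $f_B$ is finite on $\bar x$. Hence $\dim\bar x\leq\dim f_B(X_0)=\dim f_B(-X_0)$, and Theorem~\ref{thm:vanishing} gives the vanishing.
\end{proof}

Consider the morphism
\[
 \Xi=\mathrm{id}\otimes\TT(\varphi\varepsilon)-\TT(\varepsilon)\otimes\TT(\varphi):
 \ \TT(F)\longrightarrow\TT(F)\otimes\TT(\OO_X^+).
\]
By \eqref{eq:hom} it is an element of $\HH^d(\omega)$. The map $\varepsilon$ factors through $\OO_\Theta\to F$, whose dual is a morphism $\kappa:\omega\to\omega_\Theta[c-1]$.

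\begin{lemma}\label{lem:symmetry}
The class $\kappa(\Xi)\in\HH^{g-1}(\omega_\Theta)$ is zero.
\end{lemma}

\begin{proof}
There is an exact sequence $\HH^{g-1}(\OO_A(\Theta))\to\HH^{g-1}(\omega_\Theta)\to\HH^g(\OO_A)$. Up to sign, the image of $\kappa(\Xi)$ in the last group is $\Xi\circ\TT(\varepsilon)$, which is zero by the definition of $\Xi$. The first group vanishes by \eqref{eq:triple}, because $\OO_A(-\Theta)\otimes P_{x+y}$ has cohomology only in degree $g$.
\end{proof}

The Chern character argument in the next proof is adapted from \cite{HJ26,MP26}. The relation between $X$ and $S$ is the theta-duality of Pareschi--Popa \cite{PP08}.

\begin{proposition}\label{prop:criterion}
Suppose that there is a morphism $\omega\to E$, with $E\in D^{\geq0}$, that is injective on $\mathcal H^0$ and sends $\Xi$ to zero in $\HH^d(E)$. Then:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
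\item $X$ is normal and Cohen--Macaulay, and $I_X(\Theta)$ is $\GV$;
\item $\ch_i(I_X(\Theta))=0$ for $i\geq c$, and in particular $[X]=\theta^c/c!$;
\item the closed subscheme $S\subset A$ representing the condition $X+b\subseteq\Theta$ is Cohen--Macaulay of pure dimension $c-1$, and
\[
 \TT(I_X)^\vee=\OO_S,\qquad \TT'(\omega_X)=I_S[-d],\qquad
 \mathcal H^d\bigl(\TT(\OO_X)\bigr)=\omega_S .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The cone of $\omega\to E$ lies in $D^{\geq0}$. By Lemma~\ref{lem:left}, $\HH^d(\omega)\to\HH^d(E)$ is injective, so $\Xi=0$.

Complete $\varepsilon$ to a triangle $J\to\OO_A\to F$, and put $\mathcal K=\TT(J)$. The derived fibers of $\mathcal K$ lie in degrees $0,\dots,d+1$. If $X+b\subseteq\Theta$, the fiber at $b$ has nonzero $H^0$. If $X+b\not\subseteq\Theta$, then $\vartheta_b$ is a nonzero section of $\OO_X^+(\Theta_b)$. So the fiber of $\TT(\varphi\varepsilon)$ at $b$ has a left inverse $r$. Applying $\mathrm{id}\otimes r$ to the identity $\Xi=0$ gives
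\[
 \mathrm{id}=\TT(\varepsilon)\circ r\circ\TT(\varphi)
\]
on the fiber of $\TT(F)$ at $b$. The fiber of $\TT(\varepsilon)$ is thus a nonzero split surjection from $k$, hence an isomorphism. We have shown that
\[
 \Supp\mathcal K=\{b:X+b\subseteq\Theta\}.
\]
By the new intersection theorem \cite[\S9.4]{BH98}, every component of this set has codimension at most $d+1$, that is, dimension at least $c-1$.

Let $S_0$ be a component of maximal dimension $s$; note that $s<g$. Then $\ch_j\Phi(J(\Theta))=0$ for $j<g-s$, so $\ch_i(J(\Theta))=0$ for $i>s$. In particular,
\[
 \theta^{s+1}/(s+1)!=\ch_{s+1}(F(\Theta))
\]
is the class of a rational cycle supported on $X$. By \eqref{eq:pontryagin}, $X+S_0$ has dimension $g-1$. Hence $\Theta$ is the sum of $S_0$ and a component of $X$. Corollary~\ref{cor:addition} gives $s=c-1$.

Now $\mathcal K^\vee$ is locally a complex of free modules in degrees $-d-1,\dots,0$, and its support has codimension $d+1$. By the acyclicity lemma it is a Cohen--Macaulay sheaf in degree zero. Since $\TT(F)^\vee\in D^{\leq0}$, the triangle $\TT(F)^\vee\to\OO_A\to\mathcal K^\vee$ shows that $\mathcal K^\vee=\OO_S$ and $\TT(F)^\vee=I_S$ for a closed subscheme $S$. Consequently $\mathcal K=\omega_S[-d-1]$.

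The kernel of $\TT^{-1}$ is a line bundle shifted by $g$, and $\dim S=g-d-1$. Therefore $J=\TT^{-1}(\omega_S)[-d-1]$ lies in $D^{\leq0}$. This means that $F$ is a sheaf and that $\varepsilon$ is surjective. So $F=\nu_*\OO_{X^\nu}=\OO_X$ and $J=I_X$. Thus $X$ is normal, and it is Cohen--Macaulay by \eqref{eq:depthF}. A morphism $b:Q\to A$ factors through $S$ if and only if the section $b^*\TT(\varepsilon)$ vanishes, that is, if and only if $\vartheta_b$ vanishes on $X\times Q$. The remaining assertions follow from the descriptions of $\mathcal K$ and $\TT(F)^\vee$.
\end{proof}

\section{The singular locus of the theta divisor}\label{sec:singular}

Assume that $(A,[\Theta])$ is indecomposable and $g\geq4$. As $v$ runs through a basis of the invariant vector fields, the derivatives $\partial_v\vartheta$ form a basis of $H^0(\OO_\Theta(\Theta))\simeq H^1(\OO_A)$. Their common zero locus is $\Sing(\Theta)$, and they define the Gauss map $\Theta\dashrightarrow\PP^{g-1}$. The usual proof that this map is dominant needs characteristic zero. The following weaker statement will suffice.

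\begin{lemma}\label{lem:gauss}
The image of the Gauss map has dimension at least two.
\end{lemma}

\begin{proof}
Otherwise the image is a curve spanning $\PP^{g-1}$. Some hyperplane meets it with multiplicity at least $g-1\geq3$ at a general point. We obtain $D\in|\OO_\Theta(\Theta)|$ and a prime divisor $W\subset\Theta$ with $3W\leq D$.

Use the notation of Section~\ref{sec:criterion} for $X=W$. On a finite cover of $\Theta$, write $D=2D'$ with $D'$ effective and Cartier. Since $\Theta$ is normal and $2W\leq D$, we have injections
\[
 \omega\subseteq\omega_W=\omega_\Theta(W)/\omega_\Theta\hookrightarrow
 E:=\OO_\Theta^+(\Theta+D')/\OO_\Theta^+(\Theta).
\]
By Lemma~\ref{lem:symmetry}, the image of $\Xi$ in $\HH^{g-2}(E)$ maps to zero in $\HH^{g-1}(\OO_\Theta^+(\Theta))$. It therefore comes from $\HH^{g-2}(\OO_\Theta^+(\Theta+D'))$. This group vanishes by \eqref{eq:triple} and Lemma~\ref{lem:depth}. Indeed, $\Theta-D'$ is ample, so by Theorem~\ref{thm:vanishing} the sheaf $\OO_\Theta^+(D'-\Theta)\otimes P_{x+y}$ has no cohomology below degree $g-1$. Proposition~\ref{prop:criterion} now gives $[W]=\theta^2/2$. This contradicts $3W\leq D$, since $[D]=\theta^2$.
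\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
Put $d=g-3$, and let $X$ be $Z$ or $Z\cup(-Z)$. We verify the hypothesis of Proposition~\ref{prop:criterion} in both cases. Both schemes then have class $\theta^3/6$, so they coincide, and the theorem follows. Let $T=\Sing(\Theta)$, which has dimension $d$ by Proposition~\ref{prop:splinter}. Below, $\zeta$ denotes any generic point of $X$.

\emph{Step 1. A linear system.}
We choose a linear system in $|\OO_\Theta(e\Theta)|$ with base locus contained in $T$, whose base ideal $\mathfrak a$ satisfies $\mathfrak a_\zeta\subseteq\mm_\zeta^e$. If $Z$ has finite stabilizer, take $e=1$ and the system defining the Gauss map. Otherwise choose a point $b\neq0$ of the stabilizer, so that $\vartheta_b\in\mm_\zeta^2$. Take $e=4$ and the system spanned by the sections $(\partial_v\vartheta)^4$ and $\vartheta_b^2s$, for $s\in H^0(\OO_A(4\Theta-2\Theta_b))$. In this second case the associated map is generically finite, because $4\Theta-2\Theta_b$ is ample and base point free.

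Let $\pi:Y\to\Theta$ be a normal projective alteration such that $I_X\OO_Y=\OO_Y(-R_0)$ and $\mathfrak a\OO_Y=\OO_Y(-eR)$ for effective Cartier divisors $R_0$ and $R$. Then $R\geq R_0$ over a neighborhood of $\zeta$. The line bundle $H=\OO_Y(\pi^*\Theta-R)$ satisfies $H^e=\gamma^*\OO(1)$, where $\gamma:Y\to\PP^N$ is given by the linear system. Put
\[
 G=\RR\pi_*\bigl(\OO_Y^+(R)\bigr)\otimes\OO_A(\Theta).
\]
By Theorem~\ref{thm:plus}(i) there is a morphism $\OO_\Theta^+(\Theta)\to G$ that is an isomorphism off $T$. Define $E$ by the triangle
\begin{equation}\label{eq:triangle}
 E\longrightarrow\OO_\Theta^+(\Theta)[2]\longrightarrow G[2].
\end{equation}
Since $-R$ is $\pi$-semiample, Theorem~\ref{thm:plus}(ii) shows that $\OO_\Theta^+(\Theta)$ and $G$ have depth at least $d+2-\dim\bar y$ at each $y\in\Theta$. So their local cohomology along $T$ starts in degree two. As $E$ is supported on $T$, we get $E\in D^{\geq0}$. Moreover, $\mathcal H^2_T(G)$ has no nonzero local section with support of dimension less than $d$.

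\emph{Step 2. The map $\omega\xrightarrow{\kappa}\omega_\Theta[2]\to\OO_\Theta^+(\Theta)[2]$ lifts to a map $\omega\to E$ that is injective on $\mathcal H^0$.}
A morphism $\omega\to G[2]$ is the same as a map of sheaves $\omega\to\mathcal H^2_T(G)$. By Step~1, it vanishes if it vanishes at each $\zeta$. At $\zeta$, the map $\kappa$ identifies $\omega_\zeta\simeq k(\zeta)$ with the socle of $H^2_{\mm_\zeta}(\OO_{\Theta,\zeta})$. We show that this socle dies in $H^2_{\mm_\zeta}(G_\zeta)$, by the Koszul argument of Lipman--Teissier \cite{LT81}.

The ring $\OO_{\Theta,\zeta}$ is Gorenstein of dimension two and is not regular. Let $(f_1,f_2)$ be a reduction of $\mm_\zeta$. The socle is spanned by the class of $h/(f_1f_2)$, where $h$ spans the socle of $\OO_{\Theta,\zeta}/(f_1,f_2)$. Since $(f_1,f_2)\neq\mm_\zeta$, we have $h\in\mm_\zeta$. On $Y\times_\Theta\operatorname{Spec}\OO_{\Theta,\zeta}$ the functions $f_1,f_2$ generate $\OO(-R_0)$, so
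\[
 0\longrightarrow\OO(R_0)\longrightarrow\OO^{\oplus2}\longrightarrow\OO(-R_0)\longrightarrow0
\]
is exact. This is a subcomplex of the Koszul complex of $(f_1,f_2)$ with coefficients in $\OO(R)$, and $h$ is a section of its last term. Hence $h$ is zero in the second hypercohomology group of that Koszul complex. It follows that $h/(f_1f_2)$ is zero in $H^2_{\mm_\zeta}(G_\zeta)$.

So the lift exists. By Proposition~\ref{prop:splinter}, the socle does not die in $H^2_{\mm_\zeta}(\OO^+_{\Theta,\zeta})$. The lift is therefore nonzero at each $\zeta$, and hence injective on $\mathcal H^0$.

\emph{Step 3. The lift sends $\Xi$ to zero.}
By Lemma~\ref{lem:symmetry} and \eqref{eq:triangle}, it suffices to prove that $\HH^{d+1}(G)=0$. Apply Lemma~\ref{lem:depth} to \eqref{eq:triple}, first in the variable $y$ and then in $x$. Let $(x,y)$ be a point of $X\times X$ with closure $V$. The depths of $\OO_X^+$ and $F$ together contribute at least $2d-\dim V$. The cohomology in the variable $w$ is that of $\OO_Y^+\otimes H^{-1}\otimes\pi^*P_{x+y}$. Let $B$ and $t$ be attached to $x+y$ by Theorem~\ref{thm:vanishing}. Then this cohomology vanishes below degree $n=\dim\,(\gamma,f_B\pi)(Y)$. We need $2d-\dim V+n\geq d+2$, that is,
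\begin{equation}\label{eq:count}
 \dim V\leq d+n-2 .
\end{equation}

This is clear if $n=g-1=d+2$. So we may assume that $Z$ has finite stabilizer and that $\beta=\dim B\leq g-2$. The sum map sends $V$ into $t+B$, whence $\dim V\leq d+\beta$. If $\beta=0$, then \eqref{eq:count} follows from Lemma~\ref{lem:gauss}.

Suppose that $\beta>0$. If $\dim V=d+\beta$, then $t-X_1+B\subseteq X$ for a component $X_1$ of $X$. Thus $B$ stabilizes $X_1$, which is excluded. So $\dim V\leq d+\beta-1$. On the other hand, a general fiber of $f_B:\Theta\to\widehat B$ has dimension $g-1-\beta\geq1$ and meets $T$ in codimension at least two. It therefore contains a complete curve disjoint from $T$. The Gauss map is finite on this curve, since it pulls $\OO(1)$ back to $\OO(\Theta)$. Hence $n\geq\beta+1$, and \eqref{eq:count} holds.
\end{proof}

Keep the notation of Theorem~\ref{thm:gv}. For a vector bundle on an open subset of $Z$ whose complement has codimension at least two, write $\deg$ for the intersection number of its first Chern class with $\theta^{d-1}$. By duality, $\ch_4(\omega_Z)=-\ch_4(\OO_Z)$, so $\ch_4(\OO_Z)=-[K_Z]/2$. Proposition~\ref{prop:criterion}(ii) gives $\theta^4/24=\theta\cdot[Z]-[K_Z]/2$. Since $[Z]=\theta^3/6$, we obtain
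\begin{equation}\label{eq:canonical}
 2\deg\omega_Z=3\deg\OO_Z(\Theta).
\end{equation}

\begin{proposition}\label{prop:hessian}
On the smooth locus of $Z$ one has $\omega_Z^{\otimes2}\simeq\OO_Z(3\Theta)$.
\end{proposition}

\begin{proof}
Let $\mm$ be the maximal ideal of the three-dimensional regular local ring $\OO_{A,\zeta}$. We first show that the polar bilinear form of the class of $\vartheta$ in $\mm^2/\mm^3$ has rank at least two.

Let $f_1,f_2$ be two general derivatives of $\vartheta$. The scheme $\vartheta=f_1=f_2=0$ has pure codimension three and class $\theta^3=6[Z]$. By Lemma~\ref{lem:gauss} it has a component other than $Z$. So its length at $\zeta$ is at most five.

Suppose that the polar form has rank at most one. If $f_1,f_2\in\mm^2$, the length is at least eight. This is the case if $p=2$, since $\vartheta$ is then a linear combination of squares modulo $\mm^3$. If $p$ is odd, then $\vartheta\in(x^2)+\mm^3$ for a regular parameter $x$, so $f_i\in(x)+\mm^2$. Suppose, say, that $f_1\notin\mm^2$. In the regular ring $\OO_{A,\zeta}/(f_1)$, the elements $x$ and $f_2$ have order at least two, and $\vartheta$ has order at least three. The length is then at least six. Each case is a contradiction.

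By the splitting lemma and the normality of $\Theta$, we can therefore write
\[
 \vartheta=Q(x,y)+uz^{n+1}\quad\text{in }\widehat\OO_{A,\zeta}\simeq k(\zeta)[[x,y,z]],
\]
with $Q$ a nondegenerate binary quadratic form, $u$ a unit, and $n\geq1$. Call such a singularity of type $A_n$. We prove the following statement by induction on $n$.

\smallskip
\emph{Let $Z^\circ\subseteq Z$ be a smooth open subset whose complement has codimension at least two. Embed it as a closed subvariety of codimension three in a smooth variety, with normal bundle $N$. Let $D$ be a divisor of type $A_n$ at the generic point of $Z^\circ$, and put $M=\OO(D)|_{Z^\circ}$ and $\delta=\deg N-\deg M$. If $\delta>0$ and $\deg M\leq2\delta$, then $\deg M=2\delta$ and $(\det N)^2\simeq M^3$.}
\smallskip

The equation of $D$ defines a quadratic form $q:N\to M$. If $n=1$, its discriminant (its half-discriminant when $p=2$) is a nonzero section of $M^3\otimes(\det N)^{-2}$. This bundle has degree $\deg M-2\delta\leq0$. So the section vanishes nowhere, and the statement holds.

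We show that $n\geq2$ is impossible. After removing a subset of codimension two, the singular point of the conic $q=0$ defines a line subbundle $N_0\subset N$. The form induced on $N/N_0$ has nonzero discriminant, so $\deg(N/N_0)\leq\deg M$. That is, $\deg N_0\geq\delta$.

Blow up $Z^\circ$. Let $D_1$ be the strict transform of $D$, and let $Z_1\simeq Z^\circ$ be the section of the exceptional divisor given by $N_0$. Then $M_1=\OO(D_1)|_{Z_1}=M\otimes N_0^{-2}$. The normal bundle of $Z_1$ is an extension of $N_0$ by $(N/N_0)\otimes N_0^{-1}$, so $\delta$ is unchanged. The intersection of $D_1$ with the exceptional divisor is singular along $Z_1$. Thus the differential of the equation of $D_1$ along $Z_1$ is a map $N_0\to M_1$. It vanishes, because $\deg M-3\deg N_0\leq-\delta<0$. So $D_1$ is singular along $Z_1$. Its equation there is $Q(x/z,y/z)+uz^{n-1}$, so $n\geq3$ and $D_1$ has type $A_{n-2}$. Since $\deg M_1<2\delta$, this contradicts the induction hypothesis.

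By \eqref{eq:canonical}, the statement applies to $D=\Theta$ along the smooth locus of $Z$, where $\det N=\omega_Z$.
\end{proof}

\section{The hyperelliptic Jacobian characterization}\label{sec:jacobian}

Keep the notation of Theorem~\ref{thm:gv}, and let $S$ be the Cohen--Macaulay surface given by Proposition~\ref{prop:criterion} for $X=Z$. We do not need to know that $S$ is reduced or irreducible. Since $Z=-Z$, we have $S=-S$. Since $\vartheta$ and its first derivatives vanish on $Z$, we have, as in \cite[Lemma~5.1]{HJ26},
\begin{equation}\label{eq:tangent}
 0\in S,\qquad T_0S=T_0A.
\end{equation}
Finally, $\OO_S(\Theta)=\Phi(I_Z(\Theta))^\vee$ and $\ch_1(I_Z(\Theta))=\theta$, so \eqref{eq:fourier} gives
\begin{equation}\label{eq:chS}
 \ch_{g-1}(\OO_S(\Theta))=\theta^{g-1}/(g-1)! .
\end{equation}

\begin{proposition}\label{prop:curve}
There is a point $b\in S$ such that, for $\sigma(s)=b-s$, the scheme $C=S\cap\sigma(S)$ has the following properties.
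\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item It is a Gorenstein curve of class $2\theta^{g-1}/(g-1)!$, and $\omega_C$ is numerically equivalent to $2\Theta|_C$.
\item It is singular at $0$, and $\sigma$ has no fixed point on it.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:pontryagin}, every component $S_i$ of $S$ satisfies $Z+S_i=\Theta$, so $S_i$ has finite stabilizer. Hence $S$ and $b-S$ share a component for only finitely many $b$. Also, $S$ is not contained in its image $2S$ under doubling. Otherwise doubling would permute the components of $S$, and they would be translates of abelian surfaces by Theorem~\ref{thm:PR}. So we can choose $b\in S\smallsetminus2S$ with $\dim C\leq1$. Then $\sigma$ has no fixed point on $C$. By \eqref{eq:tangent}, we have $0\in C$, and $T_0C=T_0\sigma(S)$ has dimension at least two. This proves~(ii).

Since $-b\in S$, Proposition~\ref{prop:criterion}(iii) gives $H^d(\OO_Z(\Theta_{-b}))\neq0$. By duality, $\omega_Z(-\Theta_{-b})$ has a nonzero section. By Proposition~\ref{prop:hessian} and the normality of $Z$, multiplication by this section defines an injection
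\[
 \tau:\omega_Z\longrightarrow\OO_Z(3\Theta-\Theta_{-b})\simeq\OO_Z(\Theta+\Theta_b).
\]
Put $L=\OO_A(\Theta+\sigma^*\Theta)$. The theorem of the cube gives
\[
 \TT'\bigl(\OO_Z(\Theta+\Theta_b)\bigr)\simeq\sigma^*\TT(\OO_Z)\otimes L^{-1}.
\]
The cokernel of $\tau$ has dimension less than $d$, so $\mathcal H^d(\TT'(\tau))$ is surjective. By Proposition~\ref{prop:criterion}(iii), its pullback under $\sigma$ is a surjection
\[
 I_{\sigma(S)}\longrightarrow\omega_S\otimes L^{-1}.
\]
This map kills $I_SI_{\sigma(S)}$. It also kills $I_S\cap I_{\sigma(S)}$, because the two ideals agree off $C$ and $\omega_S$ is pure of dimension two. So it factors through the ideal $I_{C/S}\subset\OO_S$. The sheaves $I_{C/S}$ and $\omega_S$ are pure and have the same length at each generic point of $S$. Therefore
\[
 I_{C/S}\simeq\omega_S\otimes L^{-1}.
\]
It follows that $C$ is Cohen--Macaulay of pure dimension one. The sheaf $\omega_C=\mathcal Ext^1_S(\OO_C,\omega_S)$ is a quotient of $\mathcal Hom(I_{C/S},\omega_S)=L|_S$. As it is a faithful $\OO_C$-module, $\omega_C\simeq L|_C$. Finally, duality gives $\ch_{g-1}(\omega_S)=-\ch_{g-1}(\OO_S)$, so
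\[
 [C]=\ch_{g-1}(\OO_S)-\ch_{g-1}(\omega_S\otimes L^{-1})=2\ch_{g-1}(\OO_S(\Theta)).
\]
Now (i) follows from \eqref{eq:chS}.
\end{proof}

Curves of twice the minimal class also occur on Prym varieties; see Welters \cite{Welters87}. In our case the singular point forces a Jacobian.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The theta divisor of a nontrivial product is singular in codimension two in $A$, so $(A,[\Theta])$ is indecomposable. By Theorem~\ref{thm:criteria} we may assume that $g\geq4$, and it suffices to find an integral curve of class $\theta^{g-1}/(g-1)!$. Let $C$ and $\sigma$ be as in Proposition~\ref{prop:curve}.

For an integral curve $\Gamma\subset A$ with normalization $\widetilde\Gamma$, put $\theta_\Gamma=-\Phi([\Gamma])$. This is the pullback of the theta class of $J(\widetilde\Gamma)$ under the map $A\to J(\widetilde\Gamma)$ dual to $J(\widetilde\Gamma)\to A$. So it is a nonzero nef class in $\NS(A)$. The number $g_\Gamma$ of its nonzero eigenvalues is the dimension of the image of $J(\widetilde\Gamma)\to A$. By \eqref{eq:fourier}, the sum of its eigenvalues is
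\[
 \theta_\Gamma\cdot\theta^{g-1}/(g-1)!=\theta\cdot\Gamma .
\]
If $\sum a_j\Gamma_j$ is the cycle of $C$, then $\sum a_j\theta_{\Gamma_j}=2\theta$.

Suppose that some component $\Gamma$ has multiplicity at least two, or that $\sigma(\Gamma)\neq\Gamma$. Since $\theta_{\sigma(\Gamma)}=\theta_\Gamma$, the class $\theta-\theta_\Gamma$ is then nef. Lemma~\ref{lem:nef} gives $\theta_\Gamma=\theta$, so $[\Gamma]=\theta^{g-1}/(g-1)!$, as required.

It remains to exclude the case in which $C$ is reduced and $\sigma$ preserves each component. Let $\Gamma$ be a component through $0$, and let $h$ be the genus of $\widetilde\Gamma$. The involution $\sigma$ acts freely on $\widetilde\Gamma$, so the quotient has genus $(h+1)/2$. Since $s+\sigma(s)$ is constant, the map $J(\widetilde\Gamma)\to A$ kills the pullback of $J(\widetilde\Gamma/\sigma)$. Hence $g_\Gamma\leq(h-1)/2$. The eigenvalues of $\theta_\Gamma$ are at most two, because $2\theta-\theta_\Gamma$ is nef. The conductor of $C$ has positive degree on $\widetilde\Gamma$, because $C$ is singular at $0$. We obtain
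\[
 2h-2<\deg\omega_C|_\Gamma=2\,\theta\cdot\Gamma\leq4g_\Gamma\leq2h-2,
\]
a contradiction.
\end{proof}

\section{Base schemes in codimension two}\label{sec:base}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
We follow the construction of Debarre \cite{Debarre06}. Suppose that $\operatorname{Bs}|L|$ is generically nonreduced along a component $W$ of codimension two.

There is a simple abelian variety over $k$ of dimension greater than $\dim A$ \cite{HZ02}, and after an isogeny we may take it principally polarized. Since $p\nmid\chi(L)$, a suitable \'etale cover $B$ of it carries an ample line bundle $M$ with an isomorphism $K(L)\simeq K(M)$ that inverts the commutator pairings. Let $X$ be the quotient of $A\times B$ by the graph of this isomorphism. Then $L\boxtimes M$ descends to a principal polarization $\Theta$ on $X$ \cite[\S23]{Mumford70}. The varieties $A$ and $B$ are complementary abelian subvarieties of $X$, and $X$ satisfies \eqref{star}.

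The subvariety $B$ lies in a single indecomposable factor $X_1$ of $X$. Write $X=X_1\times X'$. Then $A=A_1\times X'$ and $L=L_1\boxtimes L'$, with $L'$ principal. Hence $W=W_1\times X'$, where $W_1$ is a generically nonreduced component of $\operatorname{Bs}|L_1|$ of codimension two. Replacing $(A,X)$ by $(A_1,X_1)$, we may assume that $(X,[\Theta])$ is indecomposable.

The pullback of $\Theta$ under the \'etale map $A\times B\to X$ has an equation $\sum s_i\boxtimes t_i$, with $s_i\in H^0(L)$ and $t_i\in H^0(M)$. At a general point $w\in W$, all $s_i$ vanish and their differentials span a space of dimension at most one. So $\sum t_i(b)\,ds_i(w)=0$ for all $b$ in the zero locus of a section of $M$. The pullback of $\Theta$ is singular at these points $(w,b)$. As $\Theta$ is normal, it follows that $\Sing(\Theta)$ has a component $Z$ of codimension three contained in the image of $W\times B$. Such a $Z$ is disjoint from a general translate of $B$. But $[Z]=\theta^3/6$ by Theorem~\ref{thm:gv}, and $\theta^3\cdot[B]\neq0$ because $\dim B\geq3$. This is a contradiction.
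\end{proof}

\begin{example}\label{ex:base}
Let $p=2$, and let $L$ be the pullback of a principal polarization under an isogeny of degree two between simple abelian surfaces. Then $|L|$ is a pencil. It has no fixed component, since every curve on a simple abelian surface is ample and the moving part already has self-intersection $4=L^2$. The base scheme is therefore finite of length four, and it is stable under translation by $K(L)$. This group scheme has order four and is its own Cartier dual, so it is not reduced. Hence $\operatorname{Bs}|L|$ is nonreduced at each of its points.
\end{example}

\end{document}
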